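\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Stable positive Einstein 4-manifolds]{Stable Einstein $4$-manifolds with positive scalar curvature and generic holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many closed $4$-manifolds carrying strictly stable Einstein metrics with positive scalar curvature and generic holonomy. These metrics are attractors of the normalized Ricci flow. The manifolds are not orientable. They show that, without a restriction on the topology, Hamilton's conjectural list of stable Einstein $4$-manifolds misses infinitely many examples, none of them locally symmetric.
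\end{abstract}

\maketitle

\section*{Introduction}

A closed Einstein manifold with positive scalar curvature shrinks to a point under the Ricci flow, and so it models a singularity. The models that one can expect to meet when starting from a generic metric are the \emph{stable} ones, at which the second variation of the total scalar curvature is nonpositive on traceless, divergence free tensors. In dimension $4$ it has long been thought that there are almost none. Hamilton conjectured a positive answer to the following question, see \cite[\S2.2]{BHM} and \cite{CHI}.

\begin{ques}[Hamilton]
Are the round $\mathbb{S}^4$ and the Fubini-Study $\mathbb{CP}^2$ the only stable closed Einstein $4$-manifolds with positive scalar curvature?
\end{ques}

Some quotients of symmetric spaces have to be added, namely $\mathbb{RP}^4$ and the quotient of $\mathbb{S}^2\times\mathbb{S}^2$ in Example \ref{exa:product}. What is at stake is whether a stable metric has to be locally symmetric, or at least to belong to a finite list. The evidence so far pointed that way. Kähler-Einstein surfaces with $b_2>1$ are unstable \cite{CHI}, and so is the Page metric \cite{HHS}. Biquard and Ozuch \cite{BO} treated all the conformally Kähler metrics, which at that time covered every known example besides the spherical ones. Ozuch then found Einstein metrics on $\#_k(\mathbb{S}^2\times\mathbb{S}^2)$ and showed that they are unstable too \cite{Ozu26b}. On the Ricci-flat side, he proved that an ALF gravitational instanton with a bounded Killing field is stable only if it is locally hyperkähler \cite{Ozu26a}.

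We show that no finite list exists.

\begin{mthm}\label{thm:main}
For every large odd integer $n$ there is a closed non-orientable $4$-manifold $M_n$, with Euler characteristic $2$ and fundamental group of order $4n(3n+1)$, and a metric $g_n$ on $M_n$ with $\Ric=3g_n$, such that:
\begin{itemize}
\item $g_n$ is \emph{strictly stable}: on traceless, divergence free tensors one has $\nabla^*\nabla-2\mathring{R}\geq c_0$, where $c_0>0$ does not depend on $n$;
\item the first nonzero eigenvalue of the Laplacian on functions is larger than $7$;
\item $g_n$ has holonomy $O(4)$ and is not locally symmetric.
\end{itemize}
In particular $g_n$ is a local maximum of the Yamabe functional, and the normalized Ricci flow starting at any nearby metric converges to $g_n$, up to scaling and diffeomorphisms.
\end{mthm}

So the $4$-dimensional Ricci flow has infinitely many compact singularity models which occur for open sets of initial metrics. Our examples do not settle Hamilton's question for orientable or simply connected manifolds. In fact their orientable covers are unstable, for a reason explained in Remark \ref{rem:cover}.

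The orientable double cover of $M_n$ is a collapsed circle fibration over a lens space, with four singular fibers lying on the Clifford torus. Two of them are modelled on the Taub-NUT space, and two on the same space with the opposite orientation. Seen from far away, these \emph{nuts} form a thin layer which joins two pieces of a Kottler metric. The proof has three ingredients. First, the stability form of the Kottler pieces is pointwise nonnegative on invariant tensors. Second, the layer contributes a nonnegative term, because the energy carried by the nuts cancels exactly the negative part of the Weyl curvature of the layer. Third, the only remaining deformations move the nuts, and on them the stability form is the Hessian of a Newtonian attraction between nuts of opposite orientations. By Earnshaw's principle this Hessian is indefinite. But on the non-orientable quotient a nut is forced to move together with its own image, and the unstable directions disappear.

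The arrangement of the nuts imitates the doubling of the Clifford torus by Kapouleas and Yang \cite{KY}. Periodic Gibbons-Hawking metrics were used in gluing constructions by Foscolo \cite{Fos} and by Hein, Sun, Viaclovsky and Zhang \cite{HSVZ}. Bubbles of both orientations interact in the work of Brendle and Kapouleas \cite{BK} and in the degenerations of Li and Sun \cite{LS}. The Kottler pieces are Dehn fillings in the sense of Anderson \cite{And}, and the same Kottler metric describes the collapse of Ozuch's examples \cite{Ozu26b}. The contribution of the nuts to the layer is a capacity term of the kind found by Cioranescu and Murat \cite{CM}.

Section \ref{sec:TN} deals with the Taub-NUT space. The approximate metrics are built in Section \ref{sec:approx} and their stability form is studied in Section \ref{sec:positivity}. We perturb them into Einstein metrics in Section \ref{sec:existence}, and prove stability in Section \ref{sec:stability}.

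\section{The stability operator and the Taub-NUT space}\label{sec:TN}

Our Laplacian $\Delta$ is nonnegative. On a Riemannian $4$-manifold, let $\mathring W$ be the action of the Weyl curvature on symmetric $2$-tensors, and put
\begin{equation}\label{eq:L}
Lh=\nabla^*\nabla h-2\mathring Wh+2h-2(\tr h)g .
\end{equation}
This operator preserves traceless tensors, and $L(ug)=(\Delta u-6u)g$. If $\Ric=3g$, then $L=\nabla^*\nabla-2\mathring R$ is the Lichnerowicz Laplacian minus $6$, and therefore
\begin{equation}\label{eq:commute}
L\nabla^2u=\nabla^2(\Delta u-6u).
\end{equation}
In that case the second variation of the total scalar curvature in a traceless, divergence free direction $h$ is $-\frac12\int\langle Lh,h\rangle$, see \cite[Chapter 4]{Bes}.

\begin{defn}
A closed Einstein manifold with $\Ric=3g$ is \emph{stable} if $L\geq0$ on traceless, divergence free tensors, and \emph{strictly stable} if $L>0$ on them.
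\end{defn}

\begin{exa}\label{exa:product}
On $(\mathbb{S}^2\times\mathbb{S}^2,g_1+g_2)$, the only traceless eigentensor of $L$ with negative eigenvalue is $g_1-g_2$. The isometry $(x,y)\mapsto(-y,x)$ generates a free action of $\Z_4$ and changes the sign of this tensor. The quotient is therefore stable.
\end{exa}

All the metrics below have the form
\begin{equation}\label{eq:ansatz}
g=V\gamma+V^{-1}\eta^2 .
\end{equation}
Here $\gamma$ is a metric on an oriented $3$-manifold, $V$ is a positive function on it, and $\eta$ is a connection form on a circle bundle, with integral $\ell$ on each fiber. Multiply a $\gamma$-orthonormal coframe by $V^{1/2}$ and add $e^4=V^{-1/2}\eta$ to get an orthonormal coframe for $g$. It gives selfdual and anti-selfdual forms $\omega_i^\pm=e^i\wedge e^4\pm e^j\wedge e^k$, where $(i,j,k)$ is cyclic. As in \cite{BO}, we write traceless symmetric tensors as compositions of such forms. We identify $-\frac12\sum h_{ij}\,\omega_i^+\circ\omega_j^-$ with the $3\times3$ matrix $h=(h_{ij})$. This is an isometry, and $\mathring Wh=W_+h+hW_-$.

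Suppose that $\gamma$ is Euclidean, with coordinates $x$, and write $D$ for the Euclidean derivative. If $d\eta=*dV$, then \eqref{eq:ansatz} is a Gibbons-Hawking metric \cite{GH}. The forms $\omega_i^+$ are parallel, $W_-=D^2V$ to first order in $V-1$, and for $c\in\R^3$
\[
\nabla^2(c\cdot x)=c\otimes D(1/V),
\]
where $c\otimes v$ is the matrix $(c_iv_j)$. Changing the sign of $d\eta$ exchanges the two orientations and transposes the matrices. Consequently, if $V=1+U_++U_-$ and $d\eta=*d(U_+-U_-)$ with $U_\pm$ harmonic, then to first order in $U_\pm$
\begin{equation}\label{eq:linear}
W_\mp=D^2U_\pm,\qquad \nabla^2(c\cdot x)=-c\otimes DU_+-DU_-\otimes c .
\end{equation}

The Taub-NUT space is the case $\ell=1$, $V=1+\frac1{4\pi r}$, $d\eta=*dV$, with $r=|x|$. The fiber over the origin is a point, the nut.

\begin{prop}\label{prop:TN}
Let $h$ be a traceless symmetric tensor on the Taub-NUT space with $\nabla h\in L^2$. Suppose that, for a constant matrix $h_0$, the mean of $|h-h_0|^2$ on the sphere of radius $r$ is $O(1/r)$. Then
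\[
\mathcal E(h):=\lim_{K\to\infty}\int_{r\leq K}\big(|\nabla h|^2-2\langle\mathring Wh,h\rangle\big)\ \geq\ \frac23|h_0|^2 .
\]
If $h_0=0$ and $\mathcal E(h)=0$, then $h=\nabla^2(c\cdot x)$ for some $c\in\R^3$.
\end{prop}

\begin{proof}
The rows of $h$ are anti-selfdual forms. Since the $\omega_i^+$ are parallel, $\nabla^*\nabla-2\mathring W$ acts on each row as the Hodge Laplacian. For a function $f(x)$, the anti-selfdual form with components $Df$ is $df\wedge\eta-V*df$. It is closed exactly when $Vf$ is harmonic on $\R^3\setminus\{0\}$.

Take $f=c\cdot x/V$. This gives a bounded, hence smooth, harmonic form $\psi$, with
\[
|\psi|^2=|c|^2-\frac1{2\pi r}\Big(|c|^2-\frac{(c\cdot x)^2}{r^2}\Big)+O(r^{-2}).
\]
Its energy is the limit of the integral of $\frac12\partial_r|\psi|^2$ on large spheres, which is $\frac23|c|^2$. Using such forms as rows, we get a solution $J=h_0+O(1/r)$ of $(\nabla^*\nabla-2\mathring W)J=0$ with $\mathcal E(J)=\frac23|h_0|^2$. We have $\nabla J=O(r^{-2})$, and $h-J$ tends to zero in the mean, so an integration by parts gives $\mathcal E(h)=\mathcal E(J)+\mathcal E(h-J)$. By Hardy's inequality $(h-J)/(1+r)\in L^2$. Hence $h-J$ can be cut off, and $\mathcal E(h-J)$ is the sum over the rows $\psi$ of $h-J$ of $2\int|d\psi|^2$. This proves the inequality.

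In the equality case, each row $\psi$ of $h$ is closed. Let $X$ generate the circle action. Then $\mathcal L_X\psi=d(X\lrcorner\psi)$ is anti-selfdual and in $L^2$. As $\psi/(1+r)\in L^2$, Stokes' theorem with a cutoff gives $\int\mathcal L_X\psi\wedge\mathcal L_X\psi=0$. So $\psi$ is invariant, and it comes from a function $f$ which is bounded near the nut. Then $Vf$ is a multiple of $1/r$ plus a harmonic function on $\R^3$. The latter is constant because $Df/(1+r)\in L^2$. Thus $Df$ is a multiple of $D(1/V)$.
\end{proof}

\section{Approximate Einstein metrics}\label{sec:approx}

We start from the Kottler metric
\[
d\tau^2+a(\tau)^2dy_1^2+b(\tau)^2(dy_2^2+d\theta^2),\qquad 0\leq\tau\leq\tau_0,
\]
where $a$ is a multiple of $\sin(\frac{3\tau}2)\cos^{-1/3}(\frac{3\tau}2)$ and $b$ is a multiple of $\cos^{2/3}(\frac{3\tau}2)$. It satisfies $\Ric=3g$. It is smooth at $\tau=0$ when $y_1$ has period $\varpi=2\pi/a'(0)$. With $T=\tan\frac{3\tau}2$ one has
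\[
A:=\frac{a'}a=\frac3{2T}+\frac T2,\qquad B:=\frac{b'}b=-T .
\]
We stop at $T=\kappa:=\sqrt{3/5}$, so that $\tau_0<\pi/6$, and we normalize $a(\tau_0)=b(\tau_0)=1$. The point of this choice is that $A=3\kappa$ and $B=-\kappa$ at $\tau_0$. On the whole interval $A\geq3\kappa\geq3|B|$.

Define $z\in[-z_0,0]$ by $dz=b\,d\tau$, with $z=0$ at $\tau_0$. The metric becomes $\bar g=\bar V\bar\gamma+\bar V^{-1}d\theta^2$, where
\[
\bar V=b^{-2},\qquad \bar\gamma=dz^2+a^2b^2dy_1^2+b^4dy_2^2 .
\]
Extend these data to $z\in[-z_0,z_0]$ using the symmetry $(y_1,y_2,z)\mapsto(y_2,y_1,-z)$. At $z=0^-$, the first $z$-derivatives of $\log(ab)$ and $\log b^2$ are $2\kappa$ and $-2\kappa$, and both second derivatives equal $-6$. So $\bar\gamma$ is $C^{2,1}$, and it is Euclidean up to $O(z)$, with determinant $1+O(z^2)$. The function $\bar V+2\kappa|z|=1+O(z^2)$ is also $C^{2,1}$. The kink of $\bar V$ will be produced by the nuts.

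Let $n$ be large and odd. Then $m=3n+1$ is even and prime to $n$. Use the coordinates $x=(s,t,z)$, where $s=(y_1+y_2)/\sqrt2$ and $t=(y_1-y_2)/\sqrt2$, and put
\[
R=\frac{\varpi}{\sqrt2\,m},\qquad R'=\frac{\varpi}{\sqrt2\,n},\qquad \ell=\kappa RR',\qquad \Gamma=\Z Re_s\oplus\Z R'e_t .
\]
Thus $3<R'/R\leq4$ and $\ell\approx R^2$. From now on the constants $C$, $c_0>0$ do not depend on $n$, and $o(1)$ refers to $n\to\infty$.

The vectors $mRe_s\pm nR'e_t$ are primitive in $\Gamma$. They have length $\varpi$ and point along the $y_1$ and $y_2$ axes. Collapsing the corresponding circles at the two ends of $\R^2/\Gamma\times[-z_0,z_0]$ gives a lens space $N$, whose fundamental group has order $2mn$. It carries the orientation preserving involutions
\[
\sigma(s,t,z)=(s+\tfrac R2,-t,-z),\qquad \iota_1(s,t,z)=(-s,-t,z),\qquad \iota_2(s,t,z)=(s,-t,-z),
\]
and $\sigma$ is free. In the torus $z=0$, consider the \emph{poles} $P=P_+\cup P_-$, where
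\[
P_+=\{p_1=(0,0),\ p_2=(\tfrac R2,\tfrac{R'}2)\},\qquad P_-=\{\sigma p_1=(\tfrac R2,0),\ \sigma p_2=(0,\tfrac{R'}2)\}.
\]
Each pole is fixed by $\iota_1$ and $\iota_2$.

Let $G$ be the Green function of $\R^3/\Gamma$ such that $G-|x|^{-1}$ is smooth at $0$ and $G+\frac{2\pi}{RR'}|z|$ decays exponentially. Put
\[
G_p=\frac\ell{4\pi}G(\cdot-p),\qquad U_\pm=\sum_{p\in P_\pm}G_p,\qquad F=*d(U_+-U_-),
\]
with the Euclidean Hodge star. By our choice of $\ell$, we have $U_\pm+\kappa|z|=O(Re^{-c_0|z|/R})$ away from the poles. On $|z|\geq R$, the form $F$ has an exponentially decaying primitive with no $dz$ component. We cut off this primitive, as well as $U_++U_-+2\kappa|z|$, in the region $z_0/2\leq|z|\leq3z_0/4$, using an even function of $z$. We keep the same notation for the result.

\begin{lem}\label{lem:bundle}
There is a circle bundle over $N\setminus P$ with a connection $\eta$, such that $d\eta=F$ and such that $\iota_1,\iota_2$ lift to maps preserving $\eta$, while $\sigma$ lifts to an involution changing the sign of $\eta$.
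\end{lem}

\begin{proof}
The flux of $F$ is $\mp\ell$ around the poles and $0$ through the horizontal tori. So $F$ is the curvature of a connection on the slab $|z|<z_0$ with the poles removed. This connection is unique once its holonomy is prescribed near $z=-z_0$. We choose it to be $-1$ along $Re_s$ and $1$ along $R'e_t$. The function $U_+-U_-$ is odd under the translations by $\frac R2e_s$ and $\frac{R'}2e_t$. Hence $F$ has no flux through the cylinders $t=R'/4$ and $s=R/4$, and the holonomy near $z=z_0$ is the same. As $m$ is even, the holonomy is trivial along the collapsing circles, and the bundle extends over the ends.

The three involutions preserve the holonomy at the ends. Moreover $\iota_j^*F=F$ and $\sigma^*F=-F$. By uniqueness, they lift as stated, except that the square of the lift of $\sigma$ might be a nontrivial rotation of the fibers.

Join a point to its image under $\sigma$ by a path. The lift of $\sigma$ followed by parallel transport back along the path is a reflection of the fiber, so its square is the identity. It follows that the square of the lift equals the holonomy around the loop formed by the path and its image. Take the path in the plane $t=0$ going from $(s,z)=(\frac R4,-Z)$ to $(\frac R4,Z)$ and then to $(\frac{3R}4,Z)$, with $Z$ close to $z_0$. The loop differs from the horizontal circle in the direction $e_s$ by the boundary of a rectangle containing one pole. Since $U_+-U_-$ is even in $t$, the form $F$ vanishes on this rectangle, and a small hemisphere around the pole carries the flux $\pm\ell/2$. The holonomy is $(-1)(-1)=1$.
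\end{proof}

Let $r$ be the Euclidean distance to $P$, and $\rho=\ell+\min(r,z_0/2)$. Let $\gamma$ be equal to $\bar\gamma$ for $r\geq2\ell$ and Euclidean for $r\leq\ell$, with a radial interpolation in between. We define $g$ by \eqref{eq:ansatz}, with
\[
V=\bar V+2\kappa|z|+U_++U_- .
\]
Near a pole, $V-\frac\ell{4\pi r}$ is $C^{2,1}$, and $\eta$ differs from the Hopf connection $\eta_0$ by a smooth form on $\R^3$. Now $x$, $r$ and $r\eta_0$ are smooth on the total space $\R^4$ of the Hopf map. So adding one point over each pole, we obtain a closed oriented manifold $\hat M$ with a $C^{2,1}$ metric $g$.

Let $\mathcal G$ be the compact group of isometries generated by the rotations of the fibers and the lifts of $\sigma,\iota_1,\iota_2$. The lift of $\sigma$, still denoted $\sigma$, is a free involution which reverses the orientation. We set
\[
M_n=\hat M/\sigma .
\]
The circle action on $\hat M$ has four fixed points, so $\chi(\hat M)=4$. The fibers are contractible, so $\pi_1(\hat M)=\pi_1(N)$. Hence $M_n$ has the topological invariants claimed in Theorem \ref{thm:main}.

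We use the frame coming from the $\gamma$-orthonormal frame which at $z=0$ is $(e_s,e_t,e_z)$ and has constant coefficients in the normalized coordinate frame of $(y_1,y_2,z)$. For a tensor $h$, we write $Dh$ for the derivatives of its components along this frame. The metric has uniformly bounded geometry at the scale $\rho$, on the local covers which unwrap the short circles. We fix $\alpha\in(0,1)$ and write $|\cdot|_{j,\alpha}$ for the supremum of the scale invariant $C^{j,\alpha}$ norms on these covers.

\begin{prop}\label{prop:approx}
The error $E=\Ric(g)-3g$ satisfies $|\rho^2E|_{0,\alpha}\leq C\ell$, and $|\Rm|\leq C(\ell\rho^{-3}+1)$. At each pole, $\ell^{-2}g$ converges to the Taub-NUT metric, with the orientation given by the sign of the pole. In the region $r\geq2\ell$, $|z|\leq z_0/2$, the connection coefficients and $DU_\pm$ are $O(\ell\rho^{-2}+1)$, and
\begin{equation}\label{eq:Weyl}
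W_\mp=D^2U_\pm+O(\ell^2\rho^{-4}+R\ell\rho^{-3}+1).
\end{equation}
\end{prop}

\begin{proof}
For $r\leq2\ell$, the metric is a Taub-NUT metric with potential $1+O(R)+\frac\ell{4\pi r}$, up to an error $O(\ell)$ in scale invariant norms. This gives the claims there.

Elsewhere $V\approx1$. Write $d\eta=*_\gamma\beta$. The Ricci tensor of \eqref{eq:ansatz} is a linear combination, with coefficients depending smoothly on $V$, of
\[
\Ric(\gamma),\qquad \Delta_\gamma V,\qquad d\beta,\qquad dV\wedge\beta,\qquad dV\otimes dV-\beta\otimes\beta .
\]
Suppose first that $|z|\leq R$, so that $\ell\rho^{-2}\geq c_0$. The first term is bounded. The functions $U_\pm$ are harmonic for the Euclidean metric, which differs from $\gamma$ by $O(z)$, so the next two terms are $O(\ell\rho^{-2})$. If the nearest pole belongs to $P_\pm$, then $\beta=\pm dV+O(1)$ and $dV=O(\ell\rho^{-2})$. So the last two terms are also $O(\ell\rho^{-2})$. For $|z|\geq R$, the same computation shows that the five terms differ from their values for $\bar g$ by $O(e^{-c_0|z|/R})$. The Hölder bounds follow in the same way.

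Finally \eqref{eq:Weyl} is \eqref{eq:linear}. The error collects the curvature of $\bar g$, the terms which are at most quadratic in the first derivatives, and the product of $D^2U_\pm$ with the deviation $O(\ell/\rho+R+\rho)$ of $V$ and $\gamma$ from their flat values.
\end{proof}

\section{Positivity transverse to the translations of the nuts}\label{sec:positivity}

The volume of $\hat M$ is comparable to $\ell^2$. We integrate with respect to $d\mu=\ell^{-2}dv_g$, and put
\[
\|h\|^2=\int(|\nabla h|^2+|h|^2)\,d\mu,\qquad Q(h)=\int\langle Lh,h\rangle\,d\mu .
\]
Cover $\hat M$ by \emph{shells}, on which $\rho$ is comparable to a dyadic number $\varrho$ between $\ell$ and $1$. For $\varrho<R$ these lie over a ball or over spherical shells around the poles. There is one shell for $\varrho\approx R$. For $\varrho>R$ they are slabs and, for $\varrho\approx1$, the two ends. The measure of a shell is comparable to $\varrho^3/\ell$ if $\varrho\leq R$, and to $\varrho$ if $\varrho\geq R$.

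\begin{lem}\label{lem:shell}
Let $h$ be a tensor with $\|h\|\leq1$. Then the mean of $|h|^2$ on every shell is at most $C$. In particular, for $K\geq1$ and $\epsilon\geq R$,
\begin{gather}
\int\frac{|h|^2}{\rho^2}\,d\mu\leq\frac CR,\qquad \int\frac{\ell|h|^2}{\rho^3}\,d\mu\leq C|\log\ell|,\qquad \int\frac{\ell|h|}{\rho^2}\,d\mu\leq CR,\label{eq:weights}\\
\int_{K\ell\leq\rho\leq\epsilon}(\ell^2\rho^{-4}+1)|h|^2\,d\mu\leq C(K^{-1}+\epsilon).\label{eq:middle}
\end{gather}
Let $h_R$ be the mean of the components of $h$ on the shell of size $R$. On a shell with $r\geq2\ell$ and $|z|\leq z_0/2$, and on its boundary, the mean of $|h-h_R|^2$ is at most $C(\ell/\varrho+\varrho)$.
\end{lem}

\begin{proof}
Let $u$ be a function with $\int|du|^2d\mu\leq1$. By the Poincaré inequality, its mean square oscillation on two consecutive shells is at most $C\varrho^2$ divided by their measure, hence at most $C(\ell/\varrho+\varrho)$. The square roots of these numbers form two convergent geometric series. Applying this to $u=|h|$, starting from $\varrho\approx1$, gives the first claim. Summing over the shells gives \eqref{eq:weights} and \eqref{eq:middle}. By \eqref{eq:middle} and the bound on the connection, $Dh$ is bounded in $L^2(\mu)$ on the region $r\geq2\ell$, $|z|\leq z_0/2$. So we can apply the same argument to the components of $h$, starting from $\varrho\approx R$. The trace inequality gives the bound on the boundary.
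\end{proof}

For $p\in P$ we define $\pi_p(h)\in\R^3$ by
\[
c\cdot\pi_p(h)=\int_{|x-p|\leq\ell}\langle h,\nabla^2(c\cdot x)\rangle\,d\mu .
\]
It measures how much $h$ translates the nut over $p$.

\begin{prop}\label{prop:coercive}
For large $n$, the following holds on $(\hat M,g)$.
\begin{enumerate}
\item If $h$ is traceless and $\pi_p(h)=0$ for all $p\in P$, then $Q(h)\geq c_0\|h\|^2$.
\item If $u$ is a function with mean zero, then $\int|du|^2\geq8\int u^2$.
\item If $\xi$ is a $\mathcal G$-invariant $1$-form, then $\int|\nabla\xi|^2\geq5\int|\xi|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that (1) fails. Then, along a sequence $n\to\infty$, there are tensors $h$ as in (1) with $\|h\|=1$ and $\limsup Q(h)\leq0$. We pass to subsequences freely, and assume $h_R\to h_0$. Fix $K$ large and $\epsilon$ small. We cut $\hat M$ into three regions.

\emph{The Kottler pieces $|z|\geq\epsilon$.} Here $g$ is exponentially close to $\bar g$. The latter is invariant under a $3$-torus, whose generators are bounded in $C^1$ and have periods $O(R)$. So $h$ differs from its average under this torus by $O(R)$ in $L^2(\mu)$. The averages converge, weakly in $H^1$ and strongly in $L^2$, to an invariant tensor $h_\infty$ defined for $z\neq0$. By Lemma \ref{lem:shell}, $h_\infty$ tends to $h_0$ on both sides of $z=0$.

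Consider the side $z<0$, and use the indices $0,1,2,3$ for the unit vectors along $\tau,y_1,y_2,\theta$. The curvature operator is diagonal. The sectional curvature is $-B^2$ on the planes $01$ and $23$, and $-AB$ on the four other coordinate planes. Covariant differentiation in the direction $i=1,2,3$ rotates the plane $0i$ at the rate $A,B,B$ respectively. Take an invariant traceless tensor, with diagonal part $\diag(u+v,u-v,w-u,-w-u)$. One finds that the integrand $|\nabla h|^2-2\langle\mathring Wh,h\rangle+2|h|^2$ of $Q$ equals
\begin{equation}\label{eq:bulk}
\begin{split}
|\partial_\tau h|^2&+8A^2h_{01}^2+2(A-B)^2(h_{12}^2+h_{13}^2+h_{02}^2+h_{03}^2)+8B^2(h_{02}^2+h_{03}^2)\\
&+8A^2v^2+16B^2uv+(24B^2-16AB)u^2 .
\end{split}
\end{equation}
Since $A\geq|B|$ and $AB<0$, the last line is positive definite in $(u,v)$. So \eqref{eq:bulk} is nonnegative. It vanishes identically only for tensors with constant components which live in the plane $(y_2,\theta)$. On the side $z>0$ the same holds with the plane $(y_1,\theta)$. Write $Q_\infty(h_\infty)\geq0$ for the integral of this density over both sides, with respect to the limit of $d\mu$.

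\emph{The nuts $r\leq K\ell$.} After rescaling by $\ell^{-1}$, the tensors $h$ converge near each pole $p$, weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$, to a tensor $h_p$ on the Taub-NUT space. By Lemma \ref{lem:shell}, $h_p$ satisfies the hypotheses of Proposition \ref{prop:TN}, with the same matrix $h_0$.

\emph{The layer $Z=\{r\geq K\ell,\ |z|\leq\epsilon\}$.} We write $\approx$ for an equality up to $O((K^{-1}+\epsilon)^{1/2})+o(1)$. By \eqref{eq:Weyl}, \eqref{eq:weights} and \eqref{eq:middle},
\[
\int_Z\langle\mathring Wh,h\rangle\,d\mu\approx\ell^{-2}\int_Z\big(\langle D^2U_-,hh^T\rangle+\langle D^2U_+,h^Th\rangle\big)\,dx\,\eta .
\]
We may replace $h$ by $h_0$ on the right. To see this, integrate the difference by parts once. The interior term is bounded by $C\int_Z(\ell\rho^{-2}+1)|h||Dh|\,d\mu$, which is $\approx0$ by \eqref{eq:middle}. The boundary term is $\approx0$ by the last claim of Lemma \ref{lem:shell}, because $\ell^{-2}\int_{\partial Z}|DU_\pm|\leq C$.

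Now $\ell^{-2}\int_ZD^2U_\pm$ is a traceless matrix, which we compute by Stokes' theorem. Since $\ell=\kappa RR'$, the two tori $|z|=\epsilon$ contribute $-2e_z\otimes e_z+o(1)$. The spheres around the poles contribute a multiple of the identity, up to $o(1)$. So the matrix tends to $\frac23I-2e_z\otimes e_z$, and
\begin{equation}\label{eq:layer}
-2\int_Z\langle\mathring Wh,h\rangle\,d\mu\approx-\frac83|h_0|^2+4|h_0e_z|^2+4|h_0^Te_z|^2 .
\end{equation}

We add the three contributions, using lower semicontinuity in the first two regions and dropping $|\nabla h|^2$ in the third. Letting $K\to\infty$ and $\epsilon\to0$, we get
\[
0\geq Q_\infty(h_\infty)+\sum_{p\in P}\Big(\mathcal E(h_p)-\frac23|h_0|^2\Big),
\]
because there are four poles. By Proposition \ref{prop:TN}, every term on the right is nonnegative, so they all vanish. Then $h_0$ lives in both planes $(y_1,\theta)$ and $(y_2,\theta)$. Being traceless, it is zero, and so $h_\infty=0$. Next $h_p=\nabla^2(c\cdot x)$ for some $c$, and $\pi_p(h)=0$ forces $h_p=0$. Therefore the zeroth order terms of $Q(h)$ tend to zero, by strong $L^2$ convergence in the first two regions and by \eqref{eq:middle} and \eqref{eq:layer} in the third. Hence $Q(h)\to1$, a contradiction.

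For (2) and (3) there is no curvature term, and by Lemma \ref{lem:shell} no $L^2$ norm is lost near $z=0$. It is therefore enough to prove a strict inequality for the invariant limits. A limit function is an $H^1$ function of the arclength on an interval of length $2\tau_0<\pi/3$. The weight on this interval is the double of $ab^2$, a multiple of $\sin3\tau$, so it is concave. By Payne and Weinberger \cite{PW}, the first nonzero Neumann eigenvalue is at least $\pi^2/(2\tau_0)^2>9$. A limit $1$-form has no $dy_1,dy_2$ components by invariance under $\iota_1$, and no $d\theta$ component by invariance under $\sigma\iota_2$. So it is of the form $f\,d\tau$, and $|\nabla\xi|^2\geq A^2|\xi|^2\geq\frac{27}5|\xi|^2$.
\end{proof}

\section{Existence of the Einstein metrics}\label{sec:existence}

\begin{prop}\label{prop:existence}
For large $n$ there is a $\mathcal G$-invariant metric $g'=g+k$ on $\hat M$ with $\Ric(g')=3g'$ and $\|k\|+|k|_{2,\alpha}\leq CR$.
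\end{prop}

\begin{proof}
We work with $\mathcal G$-invariant tensors and the norms
\[
\|k\|_*=\|k\|+|k|_{2,\alpha},\qquad \|f\|_{**}=\sup_{\|h\|\leq1}\int\langle f,h\rangle\,d\mu+|\rho^2f|_{0,\alpha}.
\]
At each pole, $\iota_1$ and $\iota_2$ generate the group of half turns around the three axes, which fixes no nonzero vector. So $\pi_p$ vanishes on invariant tensors. By Proposition \ref{prop:coercive}(1) on the traceless part and (2) on the trace, $L$ is invertible and $\|k\|\leq C\|Lk\|_{**}$. The mean of $|k|^2$ on each local cover is at most $C\|k\|^2$, by Lemma \ref{lem:shell}. Interior Schauder estimates then give
\[
\|k\|_*\leq C\|Lk\|_{**}.
\]

Let $\mathcal B=\delta+\frac12d\tr$ be the Bianchi operator of $g$. We solve
\begin{equation}\label{eq:gauged}
\Ric(g+k)-3(g+k)+\delta^*_{g+k}\mathcal Bk=E+\tfrac12Lk+\mathcal N(k)=0 .
\end{equation}
Here $\mathcal N(k)$ is a sum of terms of the types $E*k$, $\nabla(k*\nabla k)$, $\nabla k*\nabla k$ and $\Rm*k*k$, where the contractions depend smoothly on $k$. By Proposition \ref{prop:approx} and \eqref{eq:weights}, we have $\|E\|_{**}\leq CR$. Again by \eqref{eq:weights}, the pairings of the four types of terms with a tensor $h$ such that $\|h\|\leq1$ are bounded by $C$ times
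\[
R\,\|k\|_*,\qquad \|k\|_*^2,\qquad R^{-1/2}\|k\|_*^2,\qquad |\log\ell|\,\|k\|_*^2 .
\]
For the third one, we use $|\nabla k|\leq\|k\|_*/\rho$ on one factor and the Cauchy-Schwarz inequality. The Hölder bounds are immediate, and differences are estimated in the same way. So on a ball $\|k\|_*\leq CR$, the map $\mathcal N$ has Lipschitz constant $O(R^{1/2})$. The contraction principle gives a solution of \eqref{eq:gauged} in such a ball.

It remains to see that $\xi=\mathcal Bk$ vanishes. The Bianchi identity of $g'$, applied weakly to \eqref{eq:gauged}, gives $\nabla'^*\nabla'\xi=\Ric(g')\xi$. As $\Ric(g')=3g'-\delta^*_{g'}\xi$, we obtain
\[
\int\big(|\nabla'\xi|^2-3|\xi|^2\big)\,dv_{g'}=-\int(\delta^*_{g'}\xi)(\xi,\xi)\,dv_{g'} .
\]
Both $\xi$ and $\nabla'-\nabla$ are $O(R/\rho)$. By \eqref{eq:weights}, it follows that
\[
\int(|\nabla\xi|^2-3|\xi|^2)\,d\mu\leq CR^{1/2}\|\xi\|^2.
\]
Proposition \ref{prop:coercive}(3) now gives $\xi=0$. So $g'$ is Einstein, and it is smooth in harmonic coordinates \cite{DK}.
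\end{proof}

Primes will refer to $g'$. We identify the tensors of $g$ and $g'$ by the positive bundle isometry $1+O(k)$ between the two metrics. The difference of the two Weyl tensors consists of terms $\nabla(\nabla k)$, $\nabla k*\nabla k$ and $\Rm*k$, with contractions depending on $k$. Integrating the first ones by parts and using \eqref{eq:weights}, we find for the associated bilinear forms
\begin{equation}\label{eq:compare}
|Q'(h,\phi)-Q(h,\phi)|\leq CR^{1/2}\|h\|\,\|\phi\| .
\end{equation}
In particular Proposition \ref{prop:coercive}(1) also holds for $Q'$.

\section{Stability of the Einstein metrics}\label{sec:stability}

We are left with the translations of the nuts. Their effect on $Q'$ is too small to be seen by comparing $g'$ with the Taub-NUT metric near the nut. We get around this by using exact solutions of the linearized equation of $g'$, namely Hessians of harmonic functions.

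Let $\Omega_p$ be the part of $\hat M$ over the ball $|x-p|\leq R/8$. Let $\chi_p$ be a radial cutoff function at the scale $R$, equal to $1$ for $|x-p|\leq R/32$ and to $0$ for $|x-p|\geq R/16$. We write $\Delta_0$ for the Euclidean Laplacian, acting on components. By \eqref{eq:linear}, where $r\approx R$ one has $\nabla^2(c\cdot x)=\Theta(c)+O(R|c|)$, with
\[
\Theta(c)=-c\otimes DU_+-DU_-\otimes c+S(c).
\]
Here $S(c)=O(|c|)$ is the constant matrix coming from the first derivative of $\bar\gamma$ at $z=0$.

\begin{lem}\label{lem:hessian}
Let $|c|\leq1$, and let $u$ be the $g'$-harmonic function on $\Omega_p$ which equals $c\cdot(x-p)$ on the boundary. Then $\nabla'^2u-\nabla^2(c\cdot x)$ is $O(R)$ in $L^2(\Omega_p,\mu)$. On the support of $d\chi_p$,
\[
|\nabla'^2u-\Theta(c)|+R\,|D(\nabla'^2u-\Theta(c))|=o(R^{1/2}).
\]
\end{lem}

\begin{proof}
Put $v=u-c\cdot(x-p)$. The function $\Delta(c\cdot x)$ is $O(R)$, except for $\ell\leq r\leq2\ell$ where it is bounded. The difference $(\nabla'^2-\nabla^2)(c\cdot x)$ is $O(|\nabla k|)$, and $\nabla^2(c\cdot x)=O(\ell\rho^{-2})$ is bounded in $L^2(\mu)$. So $\Delta'v$ is $O(R)$ in $L^2(\mu)$. The boundary of $\Omega_p$ is mean convex and $\Ric(g')>0$, so Reilly's formula gives $\int|\nabla'^2v|^2\leq\int(\Delta'v)^2$. This proves the first claim.

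For the second one, we first improve the bound on $k$ at the scale $R$. The components of $k$ are functions of $x$. Fix a point $X_0$ of the rescaled quotient $\R^3/R^{-1}\Gamma$, away from the poles, and put
\[
\hat k(X)=R^{-3/2}\big(k(RX)-k(RX_0)\big).
\]
Since $\|k\|\leq CR$, the Dirichlet energy of $\hat k$ on any compact set avoiding the poles is eventually bounded by a constant independent of the set. On such a set, \eqref{eq:gauged} and $|k|_{2,\alpha}\leq CR$ show that $\Delta_0k=O(1)$, so $\Delta_0\hat k=O(R^{1/2})$ in $C^{0,\alpha}$. Hence a subsequence of $\hat k$ converges in $C^{2,\alpha}_{loc}$ to a harmonic function of finite energy on $T^2\times\R$ minus four points. Its singularities are removable, so it is constant. Thus $\nabla k=o(R^{1/2})$ where $r\approx R$, in the scale invariant $C^{1,\alpha}$ norm.

It follows that $\Delta'v=o(R^{1/2})$ there, in the same norm. By the first part of the proof and the Poincaré inequality, $\hat v(X)=R^{-5/2}v(p+RX)$ has bounded Dirichlet energy on the ball of radius $1/8$. Any limit is harmonic, has finite energy and vanishes on the boundary, so it is zero. By Schauder estimates $\hat v\to0$ in $C^{3,\alpha}$ away from the origin. Together with the bound on $\nabla k$, this is the second claim.
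\end{proof}

For $c=(c_p)_{p\in P}\in(\R^3)^P$, define
\begin{equation}\label{eq:M}
\mathcal M(c)=-\sum_{p\in P_+}\sum_{q\in P_-}D^2G_q(p)(c_p-c_q,c_p-c_q).
\end{equation}
This is the Hessian of the Newtonian attraction between the nuts of opposite orientations. It has size $\ell/R^3\approx R^{-1}$.

Let $u_p$ be the function of Lemma \ref{lem:hessian} for the vector $c_p$. Put
\[
H=-\sum_{p\in P_+}c_p\otimes DG_p-\sum_{q\in P_-}DG_q\otimes c_q,\qquad f=H-\sum_{p\in P}\chi_p\Theta(c_p).
\]
The singularities cancel in $f$. So $f=O(|c|)$ and $Df=O(R^{-1}e^{-c_0|z|/R}|c|)$. We cut $f$ off so that it vanishes for $r\leq\ell$ and for $|z|\geq z_0/2$, and is unchanged for $r\geq2\ell$, $|z|\leq z_0/4$. We then regard it as a traceless tensor, with $\|f\|\leq CR^{-1/2}|c|$, and define
\[
h_c=\sum_{p\in P}\chi_p\nabla'^2u_p+f .
\]
This construction commutes with $\sigma$.

\begin{prop}\label{prop:modes}
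For all $c$ and all traceless $\phi$,
\[
|Q'(h_c,\phi)|\leq o(R^{-1/2})|c|\,\|\phi\|,\qquad Q'(h_c)=\mathcal M(c)+o(R^{-1})|c|^2 .
\]
\end{prop}

\begin{proof}
We may suppose $|c|=\|\phi\|=1$. By \eqref{eq:commute} and Lemma \ref{lem:hessian},
\begin{equation}\label{eq:Lmode}
L'(\chi_p\nabla'^2u_p)=[\Delta_0,\chi_p]\Theta(c_p)+e_p-6\chi_p\nabla'^2u_p ,
\end{equation}
where $e_p=o(R^{-3/2})$ is supported in the support of $d\chi_p$. This set has measure $O(R)$, so $e_p$ pairs with $\phi$ to $o(R^{-1/2})$, by Lemma \ref{lem:shell}. The last term of \eqref{eq:Lmode} is bounded in $L^2(\mu)$.

On the other hand, before the cutoff we have $\Delta_0f=-\sum_p[\Delta_0,\chi_p]\Theta(c_p)$, and
\[
Q'(f,\phi)=\int\langle\Delta_0f,\phi\rangle\,d\mu+O(|\log\ell|).
\]
Indeed, replacing $Q'$ by $Q$ costs $O(1)$ by \eqref{eq:compare}. The curvature term is $O(|\log\ell|)$ by \eqref{eq:weights}. The derivatives of the cutoff and the connection coefficients are bounded in $L^2(\mu)$, and so is the product of $Df$ with the deviation of $V,\gamma$ from their flat values. Finally, the product of $Df$, $\phi$ and the connection coefficients has bounded integral by \eqref{eq:weights}. Adding this to \eqref{eq:Lmode} proves the first estimate.

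In particular $Q'(h_c,f)=o(R^{-1})$. Since $h_c=H+o(1)$ on the support of $d\chi_p$, formula \eqref{eq:Lmode} gives
\[
Q'(h_c)=\sum_{p\in P}I_p+o(R^{-1}),\qquad I_p=\ell^{-1}\int_{\R^3}\langle[\Delta_0,\chi_p]\Theta(c_p),H\rangle\,dx .
\]
Take $p\in P_+$ and write $H=\Theta(c_p)+f_p$, where
\[
f_p=-\sum_{p'\in P_+}(c_{p'}-c_p)\otimes DG_{p'}-\sum_{q\in P_-}DG_q\otimes(c_q-c_p)-S(c_p)
\]
is smooth and harmonic on the ball around $p$. We have $\int\langle[\Delta_0,\chi_p]\Theta,\Theta\rangle=0$, since the integrand is the divergence of $-|\Theta|^2D\chi_p$. As distributions,
\[
\Delta_0(\chi_p\Theta)=[\Delta_0,\chi_p]\Theta-\ell\,c_p\otimes D\delta_p,
\]
and the left hand side pairs to zero with $f_p$. The $G_{p'}$ are harmonic, so
\[
I_p=-\sum_{i,j}c_p^i\,\partial_j(f_p)_{ij}(p)=\sum_{q\in P_-}D^2G_q(p)(c_p,c_q-c_p).
\]
The same formula holds with $P_+$ and $P_-$ exchanged. Since $G$ is even, the sum of the $I_p$ is $\mathcal M(c)$.
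\end{proof}

The next lemma is where the quotient by $\sigma$ is used. A $\sigma$-invariant $c$ is determined by $c_1=c_{p_1}$ and $c_2=c_{p_2}$, through $c_{\sigma p_i}=(c_i^s,-c_i^t,-c_i^z)$.

\begin{lem}\label{lem:lattice}
If $c$ is $\sigma$-invariant, then $\mathcal M(c)\geq c_0R^{-1}|c|^2-CR^{-1}(c_1^s+c_2^s)^2$.
\end{lem}

\begin{proof}
By scaling we may take $R=1$, so that $3<R'\leq4$. Put $d_1=(\frac12,0,0)$ and $d_2=(0,\frac{R'}2,0)$. At these points $D^2G=\sum_{\lambda\in\Gamma}D^2|\cdot+\lambda|^{-1}$ is diagonal, by symmetry. Up to a positive factor, $\mathcal M(c)$ equals
\[
-2G_{ss}(d_2)(c_1^s-c_2^s)^2-\sum_{j=t,z}\Big(4G_{jj}(d_1)\big((c_1^j)^2+(c_2^j)^2\big)+2G_{jj}(d_2)(c_1^j+c_2^j)^2\Big).
\]
It is therefore enough to show that $G_{ss}(d_2)<0$, and that $G_{jj}(d_1)+\max(G_{jj}(d_2),0)<0$ for $j=t,z$. The bounds are then uniform, by continuity in $R'\in[3,4]$.

For $j=z$, every term of the lattice sum is negative. For the other entries, we sum first along the rows where $t$ is constant. For $t\neq0$, the function $s\mapsto(s^2+t^2)^{-1/2}$ has a positive Fourier transform. By Poisson summation, each row contributes negatively to $G_{ss}(d_2)$. For $j=t$, the row $t=0$ contributes less than $-16$ to $G_{tt}(d_1)$. A row with $t\neq0$ contributes at most $\sum2(s^2+t^2)^{-3/2}\leq4t^{-2}+2|t|^{-3}$. The sum of these bounds over $t\in\frac{R'}2\Z\setminus\{0\}$, which covers the other rows for both $d_1$ and $d_2$, is less than $8$.
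\end{proof}

The direction that remains slides all the nuts along the $s$ axis. It comes from a diffeomorphism, and the divergence free condition will exclude it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g_n$ be the metric induced by $g'$ on $M_n$. Let $h$ be a $\sigma$-invariant tensor on $\hat M$ which is traceless and divergence free for $g'$. By Lemma \ref{lem:hessian}, $\pi_p(h_c)=C_1c_p+o(|c|)$ for a constant $C_1>0$. So there is a unique decomposition
\[
h=h_c+\phi,\qquad \pi_p(\phi)=0\ \text{ for all }p\in P,
\]
and $c$ is $\sigma$-invariant.

Consider the vector field $Y=\sum\chi_p\nabla s+(1-\sum\chi_p)\partial_s$, where $\partial_s$ is lifted horizontally. It is bounded and $\nabla Y=O(\ell\rho^{-2}+1)$. Since $\partial_s$ is a Killing field of $\bar g$, we have $\mathcal L_Yg=O(\ell\rho^{-2})$. Moreover $\mathcal L_Yg=2\nabla^2s$ where $\chi_p=1$, and $\mathcal L_Yk$ is $O(R)$ in $L^2(\mu)$. By \eqref{eq:weights} and Lemma \ref{lem:hessian},
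\[
\int\langle\phi,\mathcal L_Yg'\rangle\,d\mu'=O(R)\|\phi\|,\qquad \int\langle h_c,\mathcal L_Yg'\rangle\,d\mu'=C_2\sum_{p\in P}c_p^s+o(|c|),
\]
where $C_2>0$ is twice the integral of $|\nabla^2s|^2$ on the Taub-NUT space. The sum of the two integrals vanishes, because $h$ is divergence free. Hence
\[
|c_1^s+c_2^s|\leq CR\|\phi\|+o(|c|).
\]
We combine this with Lemma \ref{lem:lattice}, Proposition \ref{prop:modes}, and Proposition \ref{prop:coercive}(1) for $Q'$. For large $n$,
\begin{align*}
Q'(h)&=Q'(h_c)+2Q'(h_c,\phi)+Q'(\phi)\\
&\geq(c_0-o(1))R^{-1}|c|^2-o(R^{-1/2})|c|\,\|\phi\|+(c_0-CR)\|\phi\|^2\\
&\geq\tfrac{c_0}2\big(R^{-1}|c|^2+\|\phi\|^2\big).
\end{align*}
Since $\int|h|^2d\mu'\leq C(|c|^2+\|\phi\|^2)$, this is the strict stability, with a uniform constant. The bound on the spectrum of functions follows from Proposition \ref{prop:coercive}(2), because $k=O(R)$.

The universal cover of $M_n$ has Euler characteristic $8mn$, so it is not a symmetric space. If its holonomy were smaller than $SO(4)$, it would be Kähler for some orientation, by Berger's classification. It would then be a del Pezzo surface, with Euler characteristic at most $11$. As $M_n$ is not orientable, the holonomy of $g_n$ is $O(4)$.

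A strictly stable Einstein metric is isolated modulo scaling and diffeomorphisms \cite[Chapter 12]{Bes}, and it is a local maximum of the Yamabe functional \cite[Chapter 4]{Bes}, \cite[Theorem C]{BWZ}. Kröncke \cite{Kro} proved the following. Suppose that a closed Einstein metric with $\Ric=\Lambda g$ is a local maximum of the Yamabe functional, and that the first nonzero eigenvalue of its Laplacian exceeds $2\Lambda$. Then the normalized Ricci flow from any nearby metric exists for all time and converges, modulo diffeomorphisms, to a nearby Einstein metric. Here $2\Lambda=6<7$, which gives the last assertion.
\end{proof}

\begin{rem}\label{rem:cover}
On $\hat M$ one can move a single nut. The restriction of $\mathcal M$ to such displacements is a traceless quadratic form, since $G$ is harmonic: this is Earnshaw's principle. It is positive on $e_z$, so it has a negative eigenvalue of size $R^{-1}$, and $Q'$ takes negative values by Proposition \ref{prop:modes}. The operator $L'$ is nonnegative on the traceless parts of Lie derivatives of the metric, because the first nonzero eigenvalue on functions exceeds $6$. So $(\hat M,g')$ is unstable, and so are its covers. The same mechanism would affect any orientable version of our construction. It remains possible that $\mathbb{S}^4$ and $\mathbb{CP}^2$ are the only orientable stable examples.
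\end{rem}

\end{document}
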